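\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\def\rr{{\mathbb R}}
\def\cc{{\mathbb C}}
\def\rn{{{\rr}^n}}
\def\cp{{\mathcal P}}
\def\ch{{\mathcal H}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Commutator inequalities for commuting tuples\\ and diagonalization modulo the trace class
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 47A55; Secondary 47B10, 28A78, 42B20.
\endgraf{\it Key words and phrases: commuting tuple, trace class, quasicentral modulus, Hausdorff measure}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

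\begin{center}
\begin{minipage}{12cm}\small
\noindent{\bf Abstract}. We prove that a commuting $n$-tuple of bounded self-adjoint operators is a trace class
perturbation of a diagonal tuple if and only if its spectral measure is carried by a set of zero length.
This determines, in particular, which normal operators are diagonal modulo the trace class.
We also find, for every $n\ge2$, the constant in Voiculescu's formula for the quasicentral modulus
relative to the Lorentz ideal $\mathcal C_n^-$. Both results follow from lower bounds for commutators with the
coordinate functions. The starting point for the constant is the gradient estimate for Fourier densities that Melas and
Gan--Jiang--Lin used for eigenvalue sums.
\end{minipage}
\end{center}
\tableofcontents

\section{Introduction}

Let $\tau=(T_1,\dots,T_n)$ be a commuting tuple of bounded self-adjoint operators on a separable Hilbert space.
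We call $\tau$ \emph{diagonal} if the space has an orthonormal basis of joint eigenvectors. We call it
\emph{diagonalizable modulo} a normed ideal $\mathcal J$ if there is a diagonal tuple $(D_1,\dots,D_n)$
with $T_j-D_j\in\mathcal J$ for all $j$. By the spectral theorem,
\begin{equation}\label{decomp}
\tau\cong\bigoplus_i\tau_{\mu_i},
\end{equation}
where the $\mu_i$ are finite measures with compact support in $\rn$, and $\tau_\mu=(x_1,\dots,x_n)$ acts by multiplication
on $L^2(\mu)$. We write $s_1(T)\ge s_2(T)\ge\cdots$ for singular values. The trace class $\mathcal C_1$ and the
Lorentz ideal $\mathcal C_n^-$ are defined by the norms
$$\|T\|_1=\sum_{i\ge1}s_i(T),\qquad |T|_n^-=\sum_{i\ge1}s_i(T)\,i^{-1+1/n}.$$

For $n=1$ the theory is classical. Extending the Weyl--von Neumann theorem, Kuroda \cite{Ku} diagonalized every
self-adjoint operator modulo any normed ideal other than $\mathcal C_1$. Kato \cite{Ka} and Rosenblum \cite{Ro} showed that
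absolutely continuous spectrum survives trace class perturbations, and there is no other obstruction; see Carey and Pincus \cite{CP}.
So a self-adjoint operator is diagonalizable modulo $\mathcal C_1$ exactly when its spectral measure is carried by a Lebesgue null set.

In 1979, Voiculescu \cite{V79} introduced the quasicentral modulus
$$k_{\mathcal J}(\tau)=\inf\ \liminf_{l\to\infty}\ \max_{1\le j\le n}\|[A_l,T_j]\|_{\mathcal J},$$
where the infimum is over sequences of finite rank operators $0\le A_l\le I$ that converge strongly to $I$.
We write $k_1$ and $k_n^-$ for the two ideals above. For these ideals, as for every ideal in which the finite rank operators are dense, he proved that
\begin{equation}\label{criterion}
\tau\ \text{is diagonalizable modulo}\ \mathcal J\quad\Longleftrightarrow\quad k_{\mathcal J}(\tau)=0 .
\end{equation}
He also proved that there is a constant $0<\gamma_n<\infty$ such that
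\begin{equation}\label{formula}
\big(k_n^-(\tau)\big)^n=\gamma_n\int_{\rn}m(x)\,dx,
\end{equation}
where $m$ is the multiplicity function of the absolutely continuous part of $\tau$. One has $\gamma_1=1/\pi$.
To our knowledge, $\gamma_n$ has not been determined for any $n\ge2$; see \cite{V19} for a survey.

Singular spectral measures have been studied mainly for ideals larger than $\mathcal C_1$.
David and Voiculescu \cite{DV} used singular integrals to bound the modulus from below in fractional dimensions $p>1$, and
Voiculescu \cite{V21} extended \eqref{formula} to certain self-similar sets. For the Schatten classes $\mathcal C_p$ with $1<p<\infty$,
Xia \cite{Xi} characterized diagonalizability in terms of the spectral measure.

As far as we know, the case of the trace class has remained open for every $n\ge2$, and thus already for one normal operator.
A covering argument shows that $k_1(\tau)=0$ if the spectral measure is carried by a set of zero length, that is,
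of zero Hausdorff measure $\ch^1$. To prove $k_1(\tau)>0$ one can apply the Kato--Rosenblum theorem to a linear combination of the $T_j$,
or use the $L^2$ boundedness of the Cauchy integral. Neither covers all sets of positive length.
A purely unrectifiable planar set of finite length has null projections in almost every direction by Besicovitch's theorem \cite{Ma},
and the Cauchy integral is unbounded on each of its subsets of positive length \cite{Le,To}.

Our starting point for $\gamma_n$ comes from spectral geometry. Let $\phi_1,\dots,\phi_k$ be orthonormal in $L^2(\Omega)$.
Melas \cite{Me} observed that Bessel's inequality, applied to $xe^{ix\cdot\xi}$, bounds the gradient of the density
$\sum_i|\hat\phi_i(\xi)|^2$. This limits how quickly the density can fall to zero. Gan, Jiang and Lin \cite{GJL} combined such gradient
bounds with rearrangement to improve the Berezin--Li--Yau and Kr\"oger inequalities for Riesz means.
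We apply the idea to the density $\langle e^{ix\cdot\xi},Ae^{ix\cdot\xi}\rangle$ of an approximate unit $A$.
Its gradient is the density of $i[A,x]$, so its fall to zero forces the commutators to be large.
For Lebesgue spectrum nothing is lost in this argument.

\begin{thm}\label{thm-constant}
For every $n\ge2$, the constant in \eqref{formula} is
$$\gamma_n=\frac1{n!}\left(\frac{n\,\Gamma(2-\frac1n)}{\pi}\right)^n .$$
In particular, $\gamma_2=\frac1{2\pi}$.
\end{thm}

The same expression gives $1/\pi$ when $n=1$. The lower bound comes from an inequality for individual operators,
Theorem \ref{thm-lorentz} below.

Our main result concerns the trace class. Define the length of a measure, and of the tuple \eqref{decomp}, by
$$\ell(\mu)=\inf\{\ch^1(E):\ E\ \text{Borel},\ \mu(\rn\setminus E)=0\},\qquad \ell(\tau)=\sum_i\ell(\mu_i).$$
Any decomposition \eqref{decomp} may be used in what follows.

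\begin{thm}\label{thm-trace}
For every $n\ge2$ there is $c_n>0$ such that every commuting $n$-tuple $\tau$ of bounded self-adjoint operators satisfies
$$c_n\,\ell(\tau)\le k_1(\tau)\le 2\,\ell(\tau).$$
\end{thm}

No regularity or rectifiability of the spectrum is assumed, and we make no attempt to optimize $c_n$.
Theorem \ref{thm-trace} settles the diagonalization problem.

\begin{cor}\label{cor-diag}
A commuting tuple of bounded self-adjoint operators is diagonalizable modulo the trace class if and only if its spectral measure is
carried by a set of zero $\ch^1$ measure. In particular, a bounded normal operator is the sum of a diagonal normal operator and a trace class operator
if and only if its spectral measure is carried by a subset of $\cc$ of zero length.
\end{cor}

Theorem \ref{thm-trace} is deduced from a commutator inequality for measures of linear growth, Theorem \ref{thm-growth} below.
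Its dual form provides a bounded substitute for the Cauchy integral on every such measure.

\begin{cor}\label{cor-dual}
Let $\mu$ be a finite measure with compact support in $\rn$, $n\ge2$. There are bounded operators $Y_1,\dots,Y_n$ on $L^2(\mu)$ with
$$\sum_{j=1}^n[Y_j,x_j]\,v=\int v\,d\mu\qquad\text{for all }v\in L^2(\mu)$$
if and only if $\sup_{x,r}\mu(B(x,r))/r<\infty$.
\end{cor}

For a general measure of linear growth, plane waves obey no Bessel inequality. We work in one coordinate at a time,
down to the scale at which the projected measure becomes too dense, and then pass to the next coordinate.
The difficulty is to add up infinitely many such steps. Each step is split into a diagonal part and two paraproducts, as in the proofs of
the $T1$ and $Tb$ theorems \cite{DJ,NTV}. The paraproducts would not be summable for arbitrary kernels. What saves them is that
the vector formed by the kernels of $[x_1,A],\dots,[x_n,A]$ is parallel to $x-y$, while each change of coordinate reveals mass in a new direction.

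Section 2 contains the sharp inequality in $\mathcal C_n^-$ and the proof of Theorem \ref{thm-constant}.

Section 3 contains the trace class inequality and the proofs of Theorem \ref{thm-trace} and of the two corollaries. It can be read independently of Section 2.

\section{Sharp Lorentz commutator inequality}

This section is devoted to Theorem \ref{thm-constant}. Throughout, $n\ge2$, and inner products are linear in the second variable.

Let $g^*$ be the non-increasing rearrangement of $|g|$, and put
$$\|g\|_{n,1}=\int_0^\infty g^*(t)\,t^{\frac1n-1}\,dt=n\int_0^\infty|\{|g|>s\}|^{1/n}\,ds .$$
For a compact operator $T$, let $s_T(t)=s_i(T)$ for $i-1<t\le i$, and put $\|T\|_*=\int_0^\infty s_T(t)\,t^{\frac1n-1}dt$.
The integral of the weight over $(i-1,i]$ is $n$ for $i=1$ and at most $(i-1)^{\frac1n-1}$ for $i\ge2$. Hence
\begin{equation}\label{norms}
\|T\|_*\le |T|_n^-+n\|T\|.
\end{equation}

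Let $\Omega\subset\rn$ be a bounded set of positive measure, and let $w_1,\dots,w_m$ be an orthonormal basis of $\cc^m$.
Write $e_{\xi,l}(x)=e^{ix\cdot\xi}w_l$ and $\kappa=(2\pi)^{-n}m|\Omega|$. For a finite rank operator $A$ on $L^2(\Omega;\cc^m)$, define
$$F_A(\xi)=\frac1{m|\Omega|}\sum_{l=1}^m\langle e_{\xi,l},Ae_{\xi,l}\rangle .$$
This function is smooth, and it tends to zero at infinity by the Riemann--Lebesgue lemma.
The next lemma replaces the pointwise gradient bound of \cite{Me,GJL} by a majorization in the manner of Berezin \cite{Be}.

\begin{lem}\label{lem-bessel}
For each $j$, we have $\|\partial_jF_A\|_{n,1}\le\kappa^{-1/n}\|[A,x_j]\|_*$.
\end{lem}
\begin{proof}
Since $\partial_{\xi_j}e_{\xi,l}=ix_je_{\xi,l}$, we have $\partial_jF_A=F_K$ with $K=i[A,x_j]$.
Let $E\subset\rn$ have finite measure, let $\theta$ be a measurable function with $|\theta|\le1$, and set
$$T=(2\pi)^{-n}\int_E\theta(\xi)\sum_l\langle e_{\xi,l},\cdot\,\rangle\,e_{\xi,l}\,d\xi .$$
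Plancherel's theorem gives $\|T\|\le1$, and the triangle inequality gives $\|T\|_1\le\kappa|E|$. Therefore
$$\Big|\int_E\theta\,\partial_jF_A\,d\xi\Big|=\kappa^{-1}|\tr(KT)|\le\kappa^{-1}\sum_is_i(K)s_i(T)\le\int_0^{|E|}s_K(\kappa t)\,dt .$$
So $\int_0^u(\partial_jF_A)^*dt\le\int_0^us_K(\kappa t)\,dt$ for every $u>0$. As $t^{\frac1n-1}$ is decreasing, Hardy's lemma yields
$\|\partial_jF_A\|_{n,1}\le\int_0^\infty s_K(\kappa t)t^{\frac1n-1}dt=\kappa^{-1/n}\|K\|_*$.
\end{proof}

The modulus takes a maximum over coordinates, and for this reason the relevant ball is not the Euclidean one.
Let $q=n/(n-1)$, let $|\xi|_q$ be the $\ell^q$ norm, and set
$$v_n=|\{|\xi|_q<1\}|=\frac{2^n\,\Gamma(2-\frac1n)^n}{(n-1)!},\qquad S_n=n\Big(\frac{v_n}n\Big)^{1/n}.$$

\begin{lem}\label{lem-sobolev}
{\rm(i)} If $F\in C^1(\rn)$ tends to zero at infinity, then $S_n|F(0)|\le\max_j\|\partial_jF\|_{n,1}$.

{\rm(ii)} For $R>1$, let $G_R(\xi)=\min\{1,(2-\log|\xi|_q/\log R)_+\}$. Then for each $j$,
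$$\|\partial_jG_R\|_{n,1}\le S_n+nv_n^{1/n}/\log R.$$
\end{lem}
\begin{proof}
Write $\xi=r\theta$ with $|\theta|_q=1$. Then $d\xi=nv_nr^{n-1}dr\,d\omega(\theta)$ for a probability measure $\omega$, and by symmetry
$\int|\theta_j|^qd\omega=1/n$.

(i) Integrating along rays and averaging in $\theta$, we get
$$|F(0)|\le\frac1{nv_n}\sum_j\int_{\rn}V_j\,|\partial_jF|\,d\xi,\qquad V_j(\xi)=\frac{|\xi_j|}{|\xi|_q^n}.$$
The set $\{V_j>s\}=\{r^{n-1}<|\theta_j|/s\}$ has measure $s^{-q}v_n/n$. Thus $V_j^*(t)=(v_n/(nt))^{1-1/n}$.
By the Hardy--Littlewood rearrangement inequality,
$$|F(0)|\le\frac1{v_n}\Big(\frac{v_n}n\Big)^{1-1/n}\max_j\|\partial_jF\|_{n,1}=S_n^{-1}\max_j\|\partial_jF\|_{n,1}.$$

(ii) The function $h=|\partial_jG_R|\log R$ equals $|\theta_j|^{q-1}/r$ for $R<r<R^2$ and vanishes elsewhere.
So $h\le1/R$. Since $(q-1)n=q$, we also have $|\{h>s\}|\le\min\{v_nR^{2n},\,s^{-n}v_n/n\}$.
Use the first bound for $s<R^{-2}$ and the second for $R^{-2}<s<R^{-1}$. This gives $\|h\|_{n,1}\le nv_n^{1/n}+S_n\log R$.
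\end{proof}

Lemma \ref{lem-bessel} and Lemma \ref{lem-sobolev}(i) together give the following.

\begin{thm}\label{thm-lorentz}
Every finite rank operator $A$ on $L^2(\Omega;\cc^m)$ satisfies
$$\max_j\|[A,x_j]\|_*\ge\frac{S_n}{2\pi}\,(m|\Omega|)^{1/n}\,|F_A(0)| .$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm-constant}]
The asserted value equals $(S_n/2\pi)^n$. Take $\Omega=[0,1]^n$.

If $0\le A_l\le I$ converge strongly to $I$, then $F_{A_l}(0)\to1$ and $\|[A_l,x_j]\|\le2$.
By \eqref{formula}, \eqref{norms} and Theorem \ref{thm-lorentz}, we obtain $(\gamma_nm)^{1/n}\ge m^{1/n}S_n/(2\pi)-2n$.
Letting $m\to\infty$ proves the lower bound.

For the upper bound let $m=1$, write $e_\xi=e^{ix\cdot\xi}$, and define
$$A_R=(2\pi)^{-n}\int G_R(\xi)\,\langle e_\xi,\cdot\,\rangle\,e_\xi\,d\xi .$$
Then $0\le A_R\le I$, $A_R$ is of trace class, and $A_R\to I$ strongly as $R\to\infty$.
An integration by parts shows that $[x_j,A_R]$ is given by the same formula with $i\partial_jG_R$ in place of $G_R$.
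If $W$ is a partial isometry of rank $k$, then $|\langle e_\xi,We_\xi\rangle|\le1$ and
$\int|\langle e_\xi,We_\xi\rangle|\,d\xi\le(2\pi)^nk$. Taking the supremum of $|\tr(W[x_j,A_R])|$ over such $W$, we find
$$\sum_{i\le k}s_i([x_j,A_R])\le\int_0^k(\partial_jG_R)^*\big((2\pi)^nt\big)\,dt\qquad(k\ge1).$$
Now sum by parts, and use $i^{\frac1n-1}\le t^{\frac1n-1}$ for $t\le i$. This gives
$|[x_j,A_R]|_n^-\le(2\pi)^{-1}\|\partial_jG_R\|_{n,1}$.
Finally, replace $A_R$ by a finite rank spectral truncation within $1/R$ of it in trace norm.
Lemma \ref{lem-sobolev}(ii) then shows that $\gamma_n^{1/n}\le S_n/(2\pi)$.
\end{proof}

\begin{rem}\rm
The quasicentral modulus has long been compared with capacities in Lorentz--Sobolev spaces; see Voiculescu \cite{V90,V22}.
The proof above identifies $2\pi\gamma_n^{1/n}$ with such a capacity, namely that of a point for the norm $\max_j\|\partial_jF\|_{n,1}$.
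\end{rem}

\section{Trace class commutator inequality}

We now turn to Theorem \ref{thm-trace}. Balls are closed, $n\ge2$, and $C$ denotes constants that depend only on $n$.
Until the proof of Theorem \ref{thm-growth}, $\mu$ is a nonzero measure with compact support such that
\begin{equation}\label{growth}
\mu(B(x,r))\le r\qquad(x\in\rn,\ r>0),
\end{equation}
and such that its image under each coordinate $x_j$ is singular with respect to Lebesgue measure.
We use a large parameter $M$, to be fixed in Lemma \ref{lem-para}, and we put $\delta=4\sqrt n/M$.
We always assume that $\delta\le1/(64\sqrt n)$.

For $t\ge1$, let $j(t)\in\{1,\dots,n\}$ be congruent to $t$ modulo $n$. We shall construct countable families $\cp_t$ of disjoint open boxes
covering $\mu$-almost every point, with $\cp_0=\{\rn\}$. The children of $Q\in\cp_{t-1}$ are boxes $Q\cap\{x_{j(t)}\in I\}$, with $I$ a bounded open interval.
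Let $\nu_Q$ be the image of $\mu|_Q$ under $x_{j(t)}$, and let $I_t(x)$ be the interval that defines the child containing $x$.
For $t>n$, an endpoint of $I_t(x)$ is called \emph{new} if it is not an endpoint of $I_{t-n}(x)$. For $t\le n$, both endpoints are new.

\begin{lem}\label{lem-boxes}
The families $\cp_t$ can be chosen with the following properties. Here $Q\in\cp_{t-1}$, $x\in Q$ and $I=I_t(x)$.
\begin{itemize}
\item[\rm(a)] $\frac M4|I|\le\nu_Q(I)\le M|I|$, and $\nu_Q(J)\le M|J|$ for every interval $J$ whose closure contains an endpoint of $I$.
\item[\rm(b)] If $t>n$, then $I\subset I_{t-n}(x)$ and $|I|\le4\delta|I_{t-n}(x)|$. A new endpoint of $I$ is at distance at least $|I|$
from the corresponding endpoint of $I_{t-n}(x)$.
\item[\rm(c)] If $R\in\cp_r$, $S\in\cp_{r+kn}$, $k\ge1$ and $S\subset R$, then $\mu(S)\le\diam S\le\delta^k\mu(R)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $U_Q$ be the union of all open intervals $J$ with $\nu_Q(J)>M|J|$. This bounded open set carries $\nu_Q$, because $\nu_Q$ is singular.
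An interval $J$ whose closure contains a point outside $U_Q$ satisfies $\nu_Q(J)\le M|J|$.
Each component $I$ of $U_Q$ satisfies $\nu_Q(I)\ge\frac M2|I|$, since a compact subset of $I$ can be covered by intervals from
the definition of $U_Q$ with overlap at most two. For $t\le n$, we use these components. We shall keep the endpoints outside $U_Q$ at every step.

Let $t>n$. Let $Q'\in\cp_{t-n}$ contain $Q$, and let $I'=(p,p')$ be the interval that defines $Q'$.
If $Q''$ is the parent of $Q'$, then $\nu_Q\le\nu_{Q''}$, and so $p,p'\notin U_Q$. Hence $U_Q\subset I'$.
For a component $I$ of $U_Q$, every side of the box $Q\cap\{x_{j(t)}\in I\}$ has length at most $4\mu(Q')/M$.
This follows from (a) at the preceding $n-1$ steps and from the bound above.
By \eqref{growth}, the box has measure at most $\delta\mu(Q')\le\delta M|I'|$. Thus $|I|\le2\delta|I'|$.

Consider the components $I$ with $\dist(I,p)<|I|$. If there are any, one of them has a largest right endpoint $y$, because they are
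disjoint and the length of each exceeds half the distance from $p$ to its right endpoint.
Replace all components contained in $(p,y)$ by the single interval $(p,y)$. Its length is at most $4\delta|I'|$, and
$\nu_Q((p,y))\ge\frac M4(y-p)$. Do the same at $p'$. Since $4\delta<\frac12$, the two modifications do not interfere.
The resulting intervals satisfy (a) and (b).

For $k=1$ in (c), each side of $S$ was chosen at one of the steps $r+1,\dots,r+n$, so its length is at most $4\mu(R)/M$.
Thus $\diam S\le\delta\mu(R)$, and $\mu(S)\le\diam S$ by \eqref{growth}. The general case follows by iteration.
\end{proof}

Let $E_t$ be the conditional expectation with respect to $\cp_t$, and let $g_Q$ be the $\mu$-average of $g$ over $Q$.
By (c), $E_t\to I$ strongly. For $Q\in\cp_s$ and $g$ with values in a Hilbert space, put
$$[g]_Q=\mu(Q)^{-1/2}\sup_{k\ge0}2^k\|g-E_{s+kn}g\|_{L^2(Q)},\qquad
O_Q(g)^2=\sum_{k\ge1}2^{-k}\|E_{s+kn}g-g_Q\|_{L^2(Q)}^2 .$$
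Let $o_s(g)^2=\sum_{Q\in\cp_s}O_Q(g)^2$. Martingale differences are orthogonal, and therefore
\begin{equation}\label{square}
\sum_{s\ge0}o_s(g)^2\le2n\|g\|_2^2,\qquad
\Big|\int_Qf\cdot(g-g_Q)\,d\mu\Big|\le C\,[f]_Q\,\mu(Q)^{1/2}O_Q(g).
\end{equation}
Here the dot is any bilinear product of norm at most one. To get the second bound, expand $f$ and $g$ in the differences $E_{s+(k+1)n}-E_{s+kn}$.

Fix $t\ge1$ and $j=j(t)$. We write $x\sim_ty$ if $x$ and $y$ lie in the same box of $\cp_{t-1}$ but in different boxes of $\cp_t$.
Let $d_t(x)>0$ be the distance from $x_j$ to the set of new endpoints of $I_t(x)$; this set is not empty, by (b).
If $x\sim_ty$, a new endpoint lies between $x_j$ and $y_j$, so $|x_j-y_j|\ge d_t(x)$. We may thus define
$$X_tv(x)=\int_{y\sim_tx}\frac{v(y)}{x_j-y_j}\,d\mu(y),\qquad f_t=X_t1 .$$
Let $\sigma_t(x)$ be the first $s\in\{t+n,t+2n,\dots\}$ such that $I_s(x)$ is at distance at least $|I_s(x)|$ from the new endpoints of $I_t(x)$.
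This is a stopping time, finite almost everywhere.

The first part of the next lemma is where plane waves enter. Lifting the measure off the line
is a form of the suppressed kernels of non-homogeneous Calder\'on--Zygmund theory; see \cite{To}.

\begin{lem}\label{lem-step}
{\rm(i)} $X_t$ is antisymmetric on $L^2(\mu)$, and $\|X_t\|\le CM$.

{\rm(ii)} $\|(I-E_{\sigma_t+kn})X_t\|\le CM2^{-k}$ for $k\ge0$.

{\rm(iii)} For $Q\in\cp_{t-1}$, we have $\int_Qf_t\,d\mu=0$ and $[f_t]_Q\le CM$.
\end{lem}
\begin{proof}
The operator $X_t$ acts separately on each $Q\in\cp_{t-1}$, where it factors through the conditional expectation given $x_j$.
To prove (i), we may therefore work on $L^2(\nu)$, $\nu=\nu_Q$, and regard $d=d_t$ as a function on the line.
By (a), $\nu([x-r,x+r])\le2Mr$ for $r\ge d(x)$. Summing over dyadic distances gives
\begin{equation}\label{poisson}
Pv(x):=\int_{|x-y|\ge d(x)}\frac{d(x)}{|x-y|^2}|v(y)|\,d\nu(y)\le8M\,\mathcal M_\nu v(x).
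\end{equation}
Here $\mathcal M_\nu$ is the centered maximal operator of $\nu$, whose norm on $L^2(\nu)$ is bounded by an absolute constant.

Let $z(x)=x+id(x)$. By (a), the image of $\nu$ under $z$ gives mass at most $3M|J|$ to each square $J\times(0,|J|]$.
Carleson's embedding theorem \cite[Chapter II]{Ga}, in its dual form, is then the Bessel inequality
$$\int_0^\infty\Big|\int v(x)\,\overline{e^{i\xi z(x)}}\,d\nu(x)\Big|^2d\xi\le CM\|v\|_{L^2(\nu)}^2 .$$
Hence the kernel
$$\frac1{z(x)-\overline{z(y)}}=-i\int_0^\infty e^{i\xi z(x)}\,\overline{e^{i\xi z(y)}}\,d\xi$$
defines an operator of norm at most $CM$. Deleting its diagonal blocks, those with $x$ and $y$ in the same interval, at most doubles the norm.
On the other blocks, the kernel differs from $1/(x-y)$ by at most $(d(x)+d(y))/|x-y|^2$. So \eqref{poisson} and its adjoint give $\|X_t\|\le CM$.
Antisymmetry is clear for functions supported where $d$ is bounded below, and these are dense.

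(ii) Let $x,x'$ lie in one box of generation $\sigma_t+kn$. By (b), $|x_j-x_j'|\le(4\delta)^k\min\{d_t(x),d_t(x')\}$.
For $y\sim_tx$ it follows that
$$\Big|\frac1{x_j-y_j}-\frac1{x_j'-y_j}\Big|\le2(4\delta)^k\frac{d_t(x)}{|x_j-y_j|^2}.$$
Average over $x'$ and apply \eqref{poisson}.

(iii) Part (i) gives $\int_Qf_t\,d\mu=0$ and $\|f_t\|_{L^2(Q)}\le CM\mu(Q)^{1/2}$.
On a child $Q'$ of $Q$ with interval $I$, we have $f_t(x)=\varphi(x_j)$. By \eqref{poisson} with $v=1$, we have
$|\varphi'|\le8M/\rho$, where $\rho=\dist(\cdot,\partial I)$. Thus, for $y,y'\in I$,
$$|\varphi(y)-\varphi(y')|\le CM\log\Big(1+\frac{|y-y'|}{\min\{\rho(y),\rho(y')\}}\Big)
\le CM\,\frac{|y-y'|^{1/4}}{\min\{\rho(y),\rho(y')\}^{1/4}} .$$
On a box of $\cp_{t+kn}$ inside $Q'$, the coordinate $x_j$ varies by at most $(4\delta)^k|I|$.
Moreover, $\nu(I\cap\{\rho\le r\})\le2Mr$ by (a). Hence
$$\|f_t-E_{t+kn}f_t\|_{L^2(Q')}^2\le CM^2(4\delta)^{k/2}|I|^{1/2}\int_I\rho^{-1/2}d\nu\le CM^24^{-k}\mu(Q'),$$
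where we used $M|I|\le4\mu(Q')$ and $4\delta\le1/16$. Sum over the children, and note that $t-1+(k+1)n\ge t+kn$.
\end{proof}

\begin{lem}\label{lem-diagonal}
For all $v,w\in L^2(\mu)$ with values in a Hilbert space, and any bilinear products of norm at most one, which may depend on $t$,
$$\sum_{t\ge1}\Big|\int(v-E_{t-1}v)\cdot X_t(w-E_{t-1}w)\,d\mu\Big|\le CM\|v\|_2\|w\|_2 .$$
\end{lem}
\begin{proof}
We first claim that, for given $x$ and $s$, at most two indices $t\le s$ with $t\equiv s\pmod n$ satisfy $\sigma_t(x)>s$.
For such a $t$, a new endpoint of $I_t(x)$ lies at distance less than $|I_s(x)|$ from $I_s(x)$.
Suppose it is the left endpoint $p_t$. If a later $t'\le s$ in the same class also had a new left endpoint, then (b) would give
$$p_s-p_t\ge p_{t'}-p_{t'-n}\ge|I_{t'}(x)|\ge|I_s(x)|,$$
a contradiction. So $t$ is the last index up to $s$ in its class with a new left endpoint, or the last with a new right endpoint. This proves the claim.

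It follows that, for all $x$, $s$ and $k\ge0$,
\begin{equation}\label{overlap}
\#\{t\ge1:\ t-1\le s<\sigma_t(x)+kn\}\le(k+4)n .
\end{equation}
Indeed, at most $(k+1)n+1$ of these indices exceed $s-(k+1)n$. The others number at most $2n$, by the claim applied to the
$n$ integers in $(s-(k+1)n,\,s-kn]$.

Put $D_{t,0}=E_{\sigma_t}-E_{t-1}$, and $D_{t,k}=E_{\sigma_t+kn}-E_{\sigma_t+(k-1)n}$ for $k\ge1$.
These are orthogonal projections with sum $I-E_{t-1}$. Expanding in the differences $E_{s+1}-E_s$ and using \eqref{overlap}, we get
$$\sum_t\|D_{t,k}v\|_2^2\le(k+4)n\|v\|_2^2 .$$
By Lemma \ref{lem-step}(i) and (ii), $\|D_{t,k}X_tD_{t,k'}\|\le CM2^{-\max\{k,k'\}}$.
Apply the Cauchy--Schwarz inequality in $t$, and then sum over $k$ and $k'$.
\end{proof}

Now let $A$ be a finite rank operator on $L^2(\mu)$ with kernel $A(x,y)$, and put
$$N=\sum_{j=1}^n\|[x_j,A]\|_1 .$$
Write the singular value decomposition of the kernel of $[x_j,A]$ as $\sum_la_{jl}(x)b_{jl}(y)$, with
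$\|a_{jl}\|_2^2=\|b_{jl}\|_2^2=s_l([x_j,A])$. Regard $a=(a_{jl})$ and $b=(b_{jl})$ as functions with values in a finite dimensional Hilbert space.
Define the bilinear map $\Lambda=(\Lambda_1,\dots,\Lambda_n)$ by $\Lambda_j(v,w)=\sum_lv_{jl}w_{jl}$. Then $|\Lambda(v,w)|\le|v||w|$,
$\|a\|_2^2=\|b\|_2^2=N$, and
\begin{equation}\label{parallel}
\Lambda(a(x),b(y))=A(x,y)\,(x-y)\qquad\text{almost everywhere}.
\end{equation}
For a box $Q$, define the paraproduct terms
$$u(Q)=\sup_{[f]_Q\le1}\Big|\Lambda\Big(a_Q,\int_Qf\,(b-b_Q)\,d\mu\Big)\Big|,\qquad
u'(Q)=\sup_{[f]_Q\le1}\Big|\Lambda\Big(\int_Qf\,(a-a_Q)\,d\mu,\,b_Q\Big)\Big|,$$
where $f$ is scalar. Let $u_s$ and $u_s'$ be their sums over $Q\in\cp_s$. The next lemma is the heart of the proof.

\begin{lem}\label{lem-para}
If $M$ is large enough, depending only on $n$, then $\sum_{s\ge0}(u_s+u_s')\le CN$.
\end{lem}
\begin{proof}
The constants $C$ below do not depend on $M$. In the suprema we may assume that $f$ has mean zero, and then
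$\|f\|_{L^2(Q)}\le\mu(Q)^{1/2}$. By the Cauchy--Schwarz inequality, $u_s,u_s'\le N$ for every $s$.

Fix $s\ge2n$ and $S\in\cp_s$. For each $j$, let $r_j$ be the integer in $(s-2n,s-n]$ congruent to $j$ modulo $n$, and let $R_j\in\cp_{r_j}$ contain $S$.
Let $h=\min_j\mu(R_j)$, which is the measure of the box of $\cp_{s-n}$ containing $S$.

\emph{Step 1: an identity for $\Lambda(a_S,b(y))$.}
Let $G_j$ be the union of the boxes of $\cp_s$ inside $R_j$ whose distance from $S$ is at least $\mu(R_j)/4$.
By (c), the other boxes of $\cp_s$ inside $R_j$ lie in a ball of radius $(\frac14+2\delta)\mu(R_j)$. So $\mu(G_j)\ge\mu(R_j)/2$ by \eqref{growth}.
By (a), the $j$-th side of $R_j$ has length at most $\delta\mu(R_j)$. Hence
\begin{equation}\label{slope}
\frac{|x_j-y_j|}{|x-y|}\le4\delta\le\frac1{2\sqrt n}\qquad(x\in G_j,\ y\in S).
\end{equation}
Let $\Pi(v)$ be the orthogonal projection of $\rn$ onto $v^\perp$, and put
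$$\Gamma(y)=\sum_{j=1}^n\frac1{\mu(G_j)}\int_{G_j}\Pi(x-y)\,d\mu(x)\qquad(y\in S).$$
A unit vector $e\in\rn$ has $|e_j|\ge n^{-1/2}$ for some $j$. For that $j$ and $x\in G_j$, \eqref{slope} shows that the $j$-th component of
$\Pi(x-y)e$ has modulus at least $1/(2\sqrt n)$. Therefore $\Gamma(y)\ge\frac1{4n}I$.
By \eqref{parallel}, $\Pi(x-y)\Lambda(a(x),b(y))=0$. Averaging this over each $G_j$ and adding, we obtain, for almost every $y\in S$,
\begin{equation}\label{identity}
\Lambda(a_S,b(y))=-\sum_{j=1}^n\frac1{\mu(G_j)}\int_{G_j}\Gamma(y)^{-1}\Pi(x-y)\,\Lambda\big(a(x)-a_S,b(y)\big)\,d\mu(x).
\end{equation}
Every entry $\phi(x,y)$ of $\Gamma(y)^{-1}\Pi(x-y)$ satisfies
\begin{equation}\label{smooth}
|\nabla_x^\alpha\nabla_y^\beta\phi|\le C\mu(R_j)^{-\alpha}h^{-\beta}\quad\text{on }G_j\times S,\qquad\alpha,\beta\in\{0,1\}.
\end{equation}

\emph{Step 2: the estimate for one box.}
Fix $j$, and write $R=R_j$ and $G=G_j$. Call a function $g$ on $G$ \emph{admissible} if $|g|\le1$ and $g$ is
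$\mu(R)^{-1}$-Lipschitz on each box of $\cp_s$ in $G$. Then $[g1_G]_R\le C$, by (c) and because $s\le r_j+2n$. Put
$$W(g)=\frac1{\mu(G)}\int_Gg\,(a-a_S)\,d\mu,\qquad\theta_j(S)=\mu(R)^{-1/2}O_R(a)+|a_S-a_R| .$$
Write $a-a_S=(a-a_R)-(a_S-a_R)$ and $b_S=b_R+(b_S-b_R)$. By \eqref{square} and the definition of $u'(R)$, every admissible $g$ satisfies
\begin{equation}\label{W}
|W(g)|\le C\theta_j(S),\qquad|\Lambda(W(g),b_S)|\le C\eta_j(S),
\end{equation}
where
$$\eta_j(S)=\frac{u'(R)}{\mu(R)}+|\Lambda(a_S-a_R,b_R)|+\theta_j(S)\,|b_S-b_R| .$$

Let $f$ have mean zero on $S$ and $[f]_S\le1$. Multiply \eqref{identity} by $f(y)$ and integrate.
Each component of $\Lambda(a_S,\int_Sfb\,d\mu)$ becomes, up to sign, a sum of $n^2$ terms
$$\int_Sf(y)\,\Lambda_l(w(y),b(y))\,d\mu(y),\qquad w(y)=W(\phi(\cdot,y)).$$
Fix $y_0\in S$. As $f$ has mean zero, such a term equals
\begin{equation}\label{two}
\int_S\Lambda_l(fw,\,b-b_S)\,d\mu+\int_Sf(y)\,\Lambda_l\big(w(y)-w(y_0),\,b_S\big)\,d\mu(y).
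\end{equation}
By \eqref{smooth}, $\phi(\cdot,y)$ is $C$ times an admissible function, and $\phi(\cdot,y)-\phi(\cdot,y')$ is $C|y-y'|/h$ times an admissible function.
By (c), the boxes of $\cp_{s+kn}$ inside $S$ have diameter at most $\delta^{k+1}h$ for $k\ge0$. So \eqref{W} gives
$$|w|\le C\theta_j(S),\qquad|w-E_{s+kn}w|\le C\delta^{k+1}\theta_j(S).$$
Comparing $fw$ with $(E_{s+kn}f)(E_{s+kn}w)$, we deduce that $[fw]_S\le C\theta_j(S)$.
We bound the first integral in \eqref{two} by \eqref{square}. We bound the second by \eqref{W}, using $|y-y_0|\le\delta h$ and $\int_S|f|\,d\mu\le\mu(S)$.
The result is
\begin{equation}\label{onebox}
u(S)\le C\sum_{j=1}^n\Big(\theta_j(S)\,\mu(S)^{1/2}O_S(b)+\delta\,\mu(S)\,\eta_j(S)\Big).
\end{equation}

\emph{Step 3: summation.}
Fix $R\in\cp_{r_j}$, and sum over the boxes $S\in\cp_s$ inside $R$. Since $s\le r_j+2n$,
$$\sum_S\mu(S)\theta_j(S)^2\le CO_R(a)^2,\qquad\sum_S\mu(S)|b_S-b_R|^2\le CO_R(b)^2 .$$
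We also have $\sum_S\mu(S)|\Lambda(a_S-a_R,b_R)|\le Cu'(R)$. To see this, treat each component of $\Lambda$ separately, and test $u'(R)$
with a suitable unimodular function that is constant on each $S$. Such a function has $[f]_R\le2$. Thus \eqref{onebox} gives
$$u_s\le C\sum_{r=s-2n+1}^{s-n}\Big(o_r(a)\big(o_s(b)+o_r(b)\big)+\delta\,u_r'\Big)\qquad(s\ge2n).$$
The only consequence of \eqref{parallel} that we used is that $\Lambda(a(x),b(y))$ is parallel to $x-y$. This is symmetric in the two variables.
So the same estimate holds with $(a,u)$ and $(b,u')$ exchanged.
Add the two estimates, and use \eqref{square} and the bound $u_s,u_s'\le N$ for $s<2n$. For every $T$ we obtain
$$\sum_{s\le T}(u_s+u_s')\le CN+C\delta\sum_{s\le T}(u_s+u_s').$$
We now fix $M$ so large that $C\delta\le\frac12$, and the lemma follows.
\end{proof}

\begin{thm}\label{thm-growth}
Let $\mu$ be any measure with compact support in $\rn$ that satisfies \eqref{growth}. Then every finite rank operator $A$ on $L^2(\mu)$ satisfies
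\begin{equation}\label{main}
|\langle1,A1\rangle|\le C\sum_{j=1}^n\|[x_j,A]\|_1 .
\end{equation}
\end{thm}
\begin{proof}
Assume first that the coordinate projections of $\mu$ are singular. Put
$$F_t=\sum_{Q\in\cp_t}\langle1_Q,A1_Q\rangle .$$
Then $F_0=\langle1,A1\rangle$, and $|F_t|\le\|A\|_1\sup_{Q\in\cp_t}\mu(Q)\to0$ by (c). With $j=j(t)$, \eqref{parallel} gives
$$F_{t-1}-F_t=\iint_{x\sim_ty}A(x,y)\,d\mu(y)\,d\mu(x)=\int\Lambda_j(a,X_tb)\,d\mu .$$
The operator $X_t$ is antisymmetric and acts separately on each $Q\in\cp_{t-1}$, and $\int_Qf_t\,d\mu=0$. So the last integral equals
\begin{align*}
&\int\Lambda_j\big(a-E_{t-1}a,\,X_t(b-E_{t-1}b)\big)\,d\mu\\
&\qquad+\sum_{Q\in\cp_{t-1}}\Lambda_j\Big(\int_Qf_t(a-a_Q)\,d\mu,\,b_Q\Big)
-\sum_{Q\in\cp_{t-1}}\Lambda_j\Big(a_Q,\int_Qf_t(b-b_Q)\,d\mu\Big).
\end{align*}
By Lemma \ref{lem-step}(iii), the two sums are together at most $CM(u_{t-1}+u_{t-1}')$ in modulus.
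Lemmas \ref{lem-diagonal} and \ref{lem-para} now show that $\sum_t|F_{t-1}-F_t|\le CMN$. Since $M$ depends only on $n$, this proves \eqref{main}.

We reduce the general case to this one. Let $\lambda$ be the natural probability measure on the four-corner Cantor set of ratio $1/4$,
placed in $[0,1]^2\times\{0\}\subset\rn$. It satisfies $\lambda(B(x,r))\le Cr$, and its coordinate projections are singular.
Given $\varepsilon>0$, define on $(\rn\times\rn,\mu\otimes\lambda)$ the map
$$x'(x,w)=\varepsilon\lfloor x/\varepsilon\rfloor+\varepsilon w,$$
with the integer part taken in each coordinate. Then $|x_j'-x_j|\le\varepsilon$.
The image $\mu'$ of $\mu\otimes\lambda$ is a finite sum of copies of $\lambda$ scaled by $\varepsilon$, one for each cube of the grid, each of mass at most $C\varepsilon$.
Its coordinate projections are singular. It satisfies $\mu'(B(x,r))\le Cr$, by \eqref{growth} for $r\ge\varepsilon$ and by the growth of $\lambda$ for $r<\varepsilon$.

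Let $\tilde A$ be the tensor product of $A$ with the projection onto the constants in $L^2(\lambda)$.
Let $A'$ be its compression to the functions of $x'$. That subspace reduces each $x_j'$ and is a copy of $L^2(\mu')$. Therefore
$$\langle1,A'1\rangle=\langle1,A1\rangle,\qquad\|[x_j',A']\|_1\le\|[x_j',\tilde A]\|_1\le\|[x_j,A]\|_1+2\varepsilon\|A\|_1 .$$
Dividing $\mu'$ by a constant divides $\langle1,A'1\rangle$ by that constant and leaves the trace norms unchanged.
Apply the first case to $\mu'/C$, and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-trace}]
We start with the lower bound. Suppose that $\tau$ contains a finite orthogonal sum $\bigoplus_p\tau_{\lambda_p}$, where each $\lambda_p$ satisfies \eqref{growth}.
Let $A$ have finite rank, and let $A^{(p)}$ be its diagonal blocks. Then $\sum_p\|[x_j,A^{(p)}]\|_1\le\|[T_j,A]\|_1$.
Apply Theorem \ref{thm-growth} to each block and let $A\to I$. This gives
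\begin{equation}\label{sum}
\sum_p\lambda_p(\rn)\le Ck_1(\tau),
\end{equation}
and the inequality extends to countable sums.

For a measure $\mu=\mu_i$ from \eqref{decomp}, let $\Theta(x)=\limsup_{r\to0}\mu(B(x,r))/r$.
A Borel set on which $\Theta<\beta$ splits into countably many Borel sets $E$ such that $(2\beta)^{-1}\mu|_E$ satisfies \eqref{growth}.
To see this, first split it into sets on which $\mu(B(x,r))\le\beta r$ for all $r$ up to a fixed $r_0$, and then into pieces of diameter at most $r_0$.
These pieces give orthogonal summands of $\tau$, since multiplying a measure by a constant does not change the unitary class of $\tau_\mu$.

If $\mu(\{\Theta=0\})>0$ for some $i$, we take $\beta$ arbitrarily small, and \eqref{sum} gives $k_1(\tau)=\infty$.
Otherwise, $\mu_i$ is carried by $\{\Theta=\infty\}$ and the sets $E_{i,k}=\{2^{k-1}\le\Theta<2^k\}$, $k\in\mathbb Z$.
We use the density theorem \cite[Theorem 6.9]{Ma}: if $\Theta\ge\beta$ on a Borel set $E$, then $\beta\ch^1(E)\le C\mu(E)$.
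It shows that $\ch^1(\{\Theta=\infty\})=0$, and with \eqref{sum} it gives
$$\ell(\tau)\le\sum_{i,k}\ch^1(E_{i,k})\le C\sum_{i,k}2^{-k}\mu_i(E_{i,k})\le Ck_1(\tau).$$

The upper bound is the usual covering argument. Assume that $\ell(\tau)<\infty$, and let $\varepsilon>0$.
For each $i$, cover $\mu_i$-almost all of $\rn$ by disjoint Borel sets $V_{i,l}$ of diameter at most $\varepsilon$, in such a way that
$\sum_{i,l}\diam V_{i,l}\le\ell(\tau)+\varepsilon$. Let $A$ be the orthogonal projection onto the span of finitely many of the vectors $1_{V_{i,l}}\in L^2(\mu_i)$.
On each of the corresponding blocks, $A$ has rank at most one and $T_j$ is within $\diam V_{i,l}$ of a scalar.
So $\|[A,T_j]\|_1\le2\ell(\tau)+2\varepsilon$. Continuous functions are dense in each $L^2(\mu_i)$. Hence, letting $\varepsilon\to0$ and
including enough sets, we obtain a sequence of such projections that converges strongly to $I$.
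\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-diag}]
By \eqref{criterion} and Theorem \ref{thm-trace}, $\tau$ is diagonalizable modulo $\mathcal C_1$ if and only if $\ell(\mu_i)=0$ for all $i$.
The infimum defining $\ell(\mu_i)$ is attained, as one sees by intersecting a minimizing sequence of sets.
So the condition says that all the $\mu_i$ are carried by one set of zero length.
For a normal operator, apply this to its real and imaginary parts. The case $n=1$ follows from the pair $(T_1,0)$, because $k_1(T_1,0)=k_1(T_1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dual}]
Suppose that $\mu$ has linear growth. By Theorem \ref{thm-growth}, the map $([x_j,A])_j\mapsto\langle1,A1\rangle$, for $A$ of finite rank,
is a well defined bounded functional on a subspace of $\mathcal C_1^{\,n}$. The Hahn--Banach theorem gives bounded operators $Y_j$ with
$$\langle1,A1\rangle=\sum_j\tr(Y_j[x_j,A])=\tr\Big(\sum_j[Y_j,x_j]\,A\Big)$$
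for all such $A$. This is the required identity.
Conversely, take $v=1_B$ with $B=B(y,r)$ in the identity, pair with $1_B$, and replace $x_j$ by $x_j-y_j$.
We get $\mu(B)^2\le2r\mu(B)\sum_j\|Y_j\|$.
\end{proof}

\end{document}
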